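# DIAMETERS OF LARGE SETS AND FOURIER ANALYSIS ON THE ROTATION GROUPS

Claude

*Autonomous unpublished manuscript*

We prove that the measure a subset of $SO(n)$ must have to guarantee that its $k$th power is the whole group is $\sin^n(\pi/k)$, up to a factor polynomial in $n$ and $k$. This settles the orthogonal and spin cases of the diameter conjecture of Ellis, Kindler, Lifshitz and Minzer, and gives the exact exponential rate for product-free sets in $SO(n)$.

**1. Introduction.** Let $G=SO(n)$ with $n\ge3$, and let $\mu$ be its Haar probability measure. For $A_1,\dots,A_k\subset G$, we write $A_1\cdots A_k$ for the set of products $g_1\cdots g_k$ with $g_i\in A_i$, and $A^k$ when all the factors equal $A$. The diameter of $G$ with respect to $A$ is the least $k$ with $A^k=G$. Let $\Delta_n(\nu)$ be the largest diameter arising from a measurable set with $\mu(A)\ge\nu$. A set $A$ is product-free if $A^2\cap A=\varnothing$.

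The inequality of Kemperman (1964) gives $\Delta_n(\nu)=O(1/\nu)$. Gowers (2008), with a multiplicity argument that goes back to Sarnak and Xue (1991), showed that large sets multiply much faster in a group without small representations; see also Nikolov and Pyber (2011). On $SO(n)$ his argument gives $A^3=G$ when $\mu(A)>n^{-1/3}$. Ellis, Kindler, Lifshitz and Minzer (2024) used hypercontractivity to prove product mixing down to measure $\exp(-cn^{1/3})$, which is therefore an upper bound for product-free sets. They showed that the exponent $1/3$ cannot be improved for mixing, and they obtained bounded diameter for measure $\exp(-cn^{1-\eta})$ with $\eta>0$ fixed. Guided by spherical caps, they conjectured that the diameter is $O(\nu^{-1/n})$ on $SO(n)$ and $\mathrm{Spin}(n)$, with corresponding bounds on $SU(n)$ and $Sp(n)$. For a fixed group and sets of sufficiently small measure, nearly optimal doubling inequalities are due to Jing, Tran and Zhang (2023) and Machado (2024). Their constants depend on the group.

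We will show that caps are extremal up to polynomial factors. If $A_1\cdots A_k\ne G$, then the geometric mean of the $\mu(A_i)$ is at most $(nk)^C\sin^n(\pi/k)$, where $C$ is an absolute constant. The conjectured diameter bound follows for $SO(n)$ and $\mathrm{Spin}(n)$ whenever $\log(1/\nu)=O(n^2)$, and caps show that it fails beyond this range. The case $k=3$ shows that the supremum of the measures of product-free subsets of $SO(n)$ is $n^{O(1)}(3/4)^{n/2}$. We do not treat $SU(n)$ or $Sp(n)$.

Our argument shares its Fourier setting with the method of Liao (2004) for Lévy processes on compact Lie groups. He controls the Peter–Weyl series of a convolution pointwise by applying the Schwarz inequality and the Parseval identity to its factors, and he computes the action of a conjugate invariant generator from the highest weights. We use a conjugate invariant differential operator of high order. Such an operator is local, so it preserves the vanishing of a convolution near a point outside the product set. We then choose its eigenvalues so that the constant term dominates the Fourier series. Optimizing an auxiliary polynomial is in the spirit of Delsarte (1973), and our choice of its zeros is guided by the constrained equilibrium measures of Rakhmanov (1996) and Dragnev and Saff (1997).

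Section 2 contains the main theorem and reduces it to the existence of a certain symmetric polynomial. A one-variable version of this polynomial is found in Section 3, and the full construction is given in Section 4. In Section 5 we deduce the results on diameters and product-free sets.

We end this section with the facts about representations that will be used; see Knapp (2002). Put
$$r=\lfloor n/2\rfloor,\qquad R=n/2,\qquad \rho_i=R-i,\qquad a_i=\rho_i^2\qquad(1\le i\le r).$$
The irreducible unitary representations $U^\lambda$ of $G$ are indexed by integer vectors with $\lambda_1\ge\dots\ge\lambda_{r-1}\ge|\lambda_r|$, where $\lambda_r\ge0$ if $n$ is odd. Let $\ell_i=\lambda_i+\rho_i$ and $u(\lambda)=(\ell_1^2,\dots,\ell_r^2)$, so that $u(0)=a=(a_1,\dots,a_r)$. By Weyl's formula, the dimension $d_\lambda$ of $U^\lambda$ satisfies
$$d_\lambda\ge D_\lambda:=\prod_{i<i'}\frac{\ell_i^2-\ell_{i'}^2}{a_i-a_{i'}}.\tag{1}$$
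Equality holds for even $n$, while for odd $n$ there is an additional factor $\prod_i\ell_i/\rho_i\ge1$.

For $f\in C^\infty(G)$, let $\hat f(\lambda)=\int fU^{\lambda*}\,d\mu$. Then
$$f=\sum_\lambda d_\lambda\operatorname{Trace}[\hat f(\lambda)U^\lambda],\qquad \|f\|_2^2=\sum_\lambda d_\lambda\|\hat f(\lambda)\|_{HS}^2,\tag{2}$$
and the first series converges uniformly with all its derivatives. Finally, a symmetric polynomial in $\ell_1^2,\dots,\ell_r^2$ is invariant under the Weyl group. Harish-Chandra's theorem [Theorem 5.44 in Knapp (2002)] therefore gives, for each symmetric polynomial $P$ in $r$ variables, a bi-invariant differential operator $\mathcal L_P$ on $G$ such that
$$\mathcal L_PU^\lambda=P(u(\lambda))U^\lambda\qquad\text{for all }\lambda.\tag{3}$$

**2. Product sets and invariant differential operators.** From now on, $k\ge3$ is an integer unless stated otherwise, and
$$s=(k-2)/2\ge1/2.$$

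PROPOSITION 1. *Let $P$ be a symmetric polynomial such that $P(a)=1$ and $|P(u(\lambda))|\le\kappa d_\lambda^{\,s}$ for all $\lambda\ne0$. If $A_1,\dots,A_k$ are measurable and $A_1\cdots A_k\neq G$, then $\prod_i\mu(A_i)\le\kappa^2$.*

PROOF. By inner regularity we may assume that the $A_i$ are compact and of positive measure. Fix $g\notin A_1\cdots A_k$. Let $f_i$ be the convolution of $1_{A_i}/\mu(A_i)$ with a smooth probability density supported near the identity. Then $\int f_i\,d\mu=1$ and $\|f_i\|_2^2\le1/\mu(A_i)$. If the support of the smoothing density is small enough, $\phi=f_1*\dots*f_k$ vanishes in a neighborhood of $g$. By (2) and (3),
$$0=\mathcal L_P\phi(g)=1+\sum_{\lambda\ne0}P(u(\lambda))\,d_\lambda\operatorname{Trace}[\hat f_k(\lambda)\cdots\hat f_1(\lambda)U^\lambda(g)].$$
Put $w_i(\lambda)=d_\lambda^{1/2}\|\hat f_i(\lambda)\|_{HS}$. The term indexed by $\lambda$ has modulus at most $|P(u(\lambda))|\,d_\lambda^{-s}\prod_iw_i(\lambda)$. The Schwarz inequality and (2) give
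$$1\le\kappa\sum_\lambda\prod_iw_i(\lambda)\le\kappa\prod_i\|f_i\|_2\le\kappa\prod_i\mu(A_i)^{-1/2}.\qquad\square$$

For $0<\theta\le\pi/2$, let $S_\theta$ be the set of $g\in G$ for which the angle between $ge_1$ and $e_1$ is less than $\theta$. Then
$$\mu(S_\theta)=\frac{\int_0^\theta\sin^{n-2}t\,dt}{\int_0^\pi\sin^{n-2}t\,dt}\ge\frac{\sin^{n-1}\theta}{\pi n},\qquad (S_{\pi/k})^k\ne G\quad\text{for }k\ge2.\tag{4}$$
The lower bound follows by inserting $\cos t$ in the numerator. The second assertion holds because, by the triangle inequality on the sphere, no element of $(S_{\pi/k})^k$ sends $e_1$ to $-e_1$. Our main theorem says that these examples are nearly optimal.

THEOREM 1. *There is an absolute constant $C$ with the following property. If $n\ge3$, $k\ge3$, and $A_1,\dots,A_k$ are measurable subsets of $SO(n)$ with $A_1\cdots A_k\ne SO(n)$, then*
$$\Big[\prod_{i=1}^k\mu(A_i)\Big]^{1/k}\le(nk)^C\sin^n(\pi/k).$$

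Since $\sin(\pi/k)\ge1/k$, the assertion is trivial for $n\le C$. By Proposition 1, Theorem 1 is therefore a consequence of the next result, which is proved in Sections 3 and 4.

THEOREM 2. *There are absolute constants $C$ and $n_0$ such that, for $n\ge n_0$ and $k\ge3$, some symmetric polynomial $P$ satisfies $P(a)=1$ and*
$$|P(u(\lambda))|\le(nk)^{Ck}\,[\sin(\pi/k)]^{kn/2}\,D_\lambda^{\,s}\qquad\text{for all }\lambda\neq0.$$

Neither $u(\lambda)$ nor $D_\lambda$ depends on the sign of $\lambda_r$, so we will assume that $\lambda_r\ge0$.

**3. A polynomial in one variable.** For $x\ge0$, let
$$V(x)=\int_{-R}^R\log|x-t|\,dt=(x+R)\log(x+R)-(x-R)\log|x-R|-n.$$
This function is increasing, and
$$v(x):=V(R+x)-V(R)=n\log(1+x/n)+x\log(1+n/x).\tag{5}$$
We will see that replacing one of the numbers $\rho_i$, say $h$, by a number $p\ge R$ produces a representation of dimension about $e^{V(p)-V(h)}$. For a polynomial $Q$, write
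$$Q[p,h]=|Q(p^2)/Q(h^2)|.$$

LEMMA 1. *Let $m$ be a positive integer, and put*
$$\sigma=\frac mR,\qquad\theta=\frac{\pi}{2\sigma+2},\qquad Y=\frac R{\sin\theta},\qquad\varepsilon=(\sin\theta)^{(\sigma+1)n}.$$
*There are numbers $z_1<\dots<z_m$ with $z_i\ge R+i-1$, and with equality whenever $R+i-1\le Y$, such that $Q(w)=\prod_{i=1}^m(w-z_i^2)$ satisfies*
$$Q[p,h]\le120\,p^4\,\varepsilon\,e^{\sigma(V(p)-V(h))}\tag{6}$$
*for all $p\in\{R,R+1,\dots\}$ and $h\in[0,R-1]$.*

PROOF. We first find a density for the zeros. For $\operatorname{Im}z>0$, define, with principal branches,
$$\zeta(z)=i\,(1-Y^2/z^2)^{-1/2},\qquad\Gamma(z)=(\sigma+1)\log\frac{\zeta(z)-\tan\theta}{\zeta(z)+\tan\theta}-i\pi,$$
where $i=\sqrt{-1}$. Both $\zeta(z)$ and the displayed fraction lie in the upper half-plane, so $\Gamma$ is holomorphic. The boundary value of $\zeta$ is $t/\sqrt{Y^2-t^2}$ for $|t|<Y$, and is purely imaginary for $|t|>Y$. Thus $\Gamma$ extends continuously to the real line, apart from logarithmic singularities at $\pm R$.

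At infinity the fraction is $e^{2i\theta}+O(|z|^{-2})$. Since $2\theta(\sigma+1)=\pi$, we have $\Gamma(z)=O(|z|^{-2})$. Cauchy's theorem now gives
$$\Gamma(z)=\int_{\mathbb R}\frac{\tau(t)}{z-t}\,dt,\qquad\int_{\mathbb R}\tau(t)\,dt=0,$$
where $\tau=-\pi^{-1}\operatorname{Im}\Gamma$ on $\mathbb R$. Explicitly,
$$\tau(t)=\begin{cases}-\sigma,&|t|<R,\\ 1,&R<|t|\le Y,\\ 1-\theta^{-1}\arctan\big(\tan\theta\,\sqrt{1-Y^2/t^2}\,\big),&|t|>Y.\end{cases}$$
In particular, $0<\tau\le1$ on $(R,\infty)$ and $\int_R^\infty\tau=\sigma R=m$.

The potential $W(x)=\int\log|x-t|\,\tau(t)\,dt$ is locally absolutely continuous, with derivative $\operatorname{Re}\Gamma(x)$. This derivative is zero for $x>Y$. At $x=Y\sin\varphi$, where $0<\varphi<\pi/2$, it equals
$$(\sigma+1)\log\frac{|\sin(\varphi-\theta)|}{\sin(\varphi+\theta)}<0.$$
We integrate by parts, using $\sin\varphi-\sin\theta$ as a primitive of $\cos\varphi$, and obtain
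$$\begin{aligned}W(R)-W(Y)&=(\sigma+1)Y\int_\theta^{\pi/2}\cos\varphi\,\log\frac{\sin(\varphi+\theta)}{\sin(\varphi-\theta)}\,d\varphi\\&=(\sigma+1)Y\sin2\theta\int_\theta^{\pi/2}\frac{d\varphi}{\sin\varphi+\sin\theta}\\&=(\sigma+1)\,n\left[\log\frac{\sin((\varphi+\theta)/2)}{\cos((\varphi-\theta)/2)}\right]_{\varphi=\theta}^{\varphi=\pi/2}=-\log\varepsilon.\end{aligned}$$
Let $p>Y$ and $0\le h\le R-1$, and put $\psi(t)=\log\big(|p^2-t^2|/(t^2-h^2)\big)$. Because $W(p)=W(Y)$ and $W(h)\ge W(R)$,
$$\int_R^\infty\psi\tau\,dt=W(p)-W(h)+\sigma(V(p)-V(h))\le\log\varepsilon+\sigma(V(p)-V(h)).\tag{7}$$

Now define $z_i$ by $\int_R^{z_i}\tau=i-1$ for $1\le i\le m$, and put $z_{m+1}=\infty$. The stated properties of the $z_i$ follow from those of $\tau$. Since $Y-R<m$, every $p\in\{R,R+1,\dots\}$ with $p\le Y$ is one of the $z_i$, and (6) is trivial for such $p$.

For $p>Y$, consider the majorant of $\psi$ given by
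$$\psi_1(t)=\log\frac{\max(|p-t|,1)}{t-h}+\log\frac{t+p}{t+h},\qquad t\ge R.$$
We have $\int_R^\infty(\psi_1-\psi)\tau\,dt\le2$. The first term of $\psi_1$ has variation at most $2\log(2p)$ on $[R,p+1]$. On $[p+1,\infty)$ it is monotone, with variation at most $\log(2p)$. The second term is monotone on $[R,\infty)$, also with variation at most $\log(2p)$. Each interval $[z_i,z_{i+1})$ has $\tau$-mass one, so
$$\log Q[p,h]\le\sum_i\psi_1(z_i)\le\int_R^\infty\psi\tau\,dt+2+4\log(2p).$$
Together with (7) and $16e^2<120$, this proves (6). $\square$

**4. A polynomial in the highest weight.** The obvious candidate for Theorem 2 is $\prod_iQ(u_i)/Q(a_i)$, with $\sigma$ close to $s$. Its total degree is too high, and it grows faster than $D_\lambda^s$ when many of the $\lambda_i$ are large. We will keep a small part of this product and truncate the rest.

Fix $\delta\in(0,1/200)$ so small that
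$$\min\Big\{\frac1{10\sqrt\delta},\ \frac14\log\frac1{3\sqrt\delta}\Big\}\ge1000,\tag{8}$$
and let $K=\lceil48/\delta\rceil$. Two more absolute constants, $J$ and then $T\ge9K$, will be chosen below. Throughout, $n$ exceeds an absolute constant that is chosen last. No constant depends on $k$.

We use Lemma 1, and its notation, with $m=\lfloor s(R-T)\rfloor$. Put $q=\lceil\delta sn\rceil$. For large $n$,
$$s/2\le\sigma\le s,\qquad\delta n/2\le q\le2\delta sn\le sn/100,\qquad m-q\ge r/5.\tag{9}$$
Since $\sin\theta\ge1/(\sigma+1)\ge1/k$ and $\sigma+1\le3s$, we also have
$$k^{-3sn}\le\varepsilon\le1.\tag{10}$$

For $\sigma\ge1/4$ one has $1/\sin\theta-1\ge\sigma/20$. This follows from $\theta\le2\pi/5$ when $\sigma\le1$, and from $\sin\theta\le\theta$ when $\sigma\ge1$. Hence $Y-R\ge sn/80\ge q$, and we may factor
$$Q=Q_0Q_1,\qquad Q_0(w)=\prod_{i=1}^q\big(w-(R+i-1)^2\big).$$

Let $\chi(w)=\prod_{b=1}^r(w-a_b)$. For $1\le b\le r$, put
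$$L_b(w)=\frac{\chi(w)}{(w-a_b)\chi'(a_b)},\qquad f_b(w)=L_b(w)\Big(\frac{Q_1(w)}{Q_1(a_b)}-1\Big).$$
The $L_b$ are the Lagrange polynomials for the nodes $a_1,\dots,a_r$, and every $f_b$ vanishes at all these nodes. For $H\subset\{1,\dots,r\}$, let $g^H_b=f_b$ if $b\in H$, and $g_b^H=L_b$ otherwise. Define
$$P_H(u)=\frac{\det[g_b^H(u_i)]_{i,b}}{\det[L_b(u_i)]_{i,b}},\qquad P_1=\sum_{|H|\le K}P_H,\qquad P(u)=P_1(u)\prod_{i=1}^r\frac{Q_0(u_i)}{Q_0(a_i)}.\tag{11}$$
The denominator of $P_H$ is the multiple of the Vandermonde determinant that equals $1$ at $a$. Thus $P$ is a symmetric polynomial with $P(a)=1$, and this denominator equals $D_\lambda$ at $u(\lambda)$.

Fix $\lambda\ne0$, and let $j\ge1$ be the number of indices $i$ with $\ell_i\ge R$, that is, with $\lambda_i\ge i$. For $i\le j$, write
$$\ell_i=p_i=R+x_i,\qquad x_i=\lambda_i-i.$$
The numbers $\ell_{j+1},\dots,\ell_r$ are distinct members of $\{\rho_1,\dots,\rho_r\}$. We call the remaining members $h_1,\dots,h_j$ of this set the holes. Then
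$$|P(u(\lambda))|=|P_1(u(\lambda))|\prod_{i=1}^jQ_0[p_i,h_i].\tag{12}$$
This vanishes unless $x_j\ge q$. We call $\lambda$ admissible if $x_j\ge q$, and we need only consider such $\lambda$.

Put $y_i=1+\lambda_i/n$ for $1\le i\le r$. By (1), $D_\lambda=\prod_iF_i$, where
$$F_i=\prod_{i'>i}\Big(1+\frac{\lambda_i-\lambda_{i'}}{i'-i}\Big)\Big(1+\frac{\lambda_i+\lambda_{i'}}{n-i-i'}\Big).\tag{13}$$
The first bracket is at least $y_i/y_{i'}\ge1$, and the second is at least $y_i$. Therefore
$$F_i\ge\prod_{i'>i}\frac{y_i^2}{y_{i'}}\ge1\quad\text{for all }i,\qquad F_i\ge y_i^{n/5}\quad\text{for }i\le r/2.\tag{14}$$
If $\lambda$ is admissible, then $s\ge k/6$ and Bernoulli's inequality give
$$y_i\ge1+x_i/n\ge1+\delta k/6\ge k^{\delta/6}\qquad\text{for }i\le j.\tag{15}$$

LEMMA 2. *Let $B(x)=e^{15\delta sn}(1+x/n)^{sn/50}$. Suppose that $\lambda$ is admissible and $i\le j$.*

(a) *For every hole $h$, we have $Q_0[p_i,h]\le B(x_i)$ and $Q_0[p_i,h]\le e^{3n}y_i^{2q}$.*

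(b) *$B(x_i)\le e^{sv(x_i)/8}$.*

(c) *If $i\le r/2$, then $B(x_i)\le F_i^{s/8}$.*

PROOF. Write $x=x_i$ and $y=1+x/n\le y_i$. Since $0\le h\le R-1$,
$$Q_0[p_i,h]\le Q_0[p_i,R-1]\le\binom xq\Big(\frac{n+x}{n-1}\Big)^q\le\Big(\frac{6xy}q\Big)^q.$$
The second bound in (a) follows from $x\le ny$ and $(6n/q)^q\le e^{3n}$. For the first, let $\beta=sn/(100q)\ge1$. Then $y^\beta\ge\beta x/n\ge x/(200q)$, so by (9),
$$(6xy/q)^q\le1200^qy^{2\beta q}\le B(x).$$

By (5), $v(x)\ge n\log y$. Since $x\ge\delta n/2$, (5) and (8) also give $v(x)\ge(\delta n/2)\log(2/\delta)\ge1000\delta n$. Hence $\log B(x)\le(0.015+0.02)\,sv(x)$, which proves (b).

For (c), we claim that $\log F_i\ge1000\delta n$. If $j\ge\sqrt\delta\,n$, then $\lambda_i\ge j$ and (14) give $\log F_i\ge\sqrt\delta\,n/10$. Suppose instead that $j<\sqrt\delta\,n$. For $i'>j$ we have $\lambda_{i'}\le j$, whereas $\lambda_i\ge j+q$. The first brackets in (13) then give, for large $n$,
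$$\log F_i\ge\sum_{\sqrt\delta\,n\le i'\le r}\log\Big(1+\frac{\delta n}{2i'}\Big)\ge\frac{\delta n}4\log\frac1{3\sqrt\delta}.$$
In both cases the claim follows from (8). Using (14) again, we get $\log B(x)\le(0.015+0.1)\,s\log F_i$, which proves (c). $\square$

We first treat large $j$, where rough information about $P_1$ is enough.

LEMMA 3. *There is an absolute constant $J$, independent of $T$, such that $|P(u(\lambda))|\le\varepsilon D_\lambda^s$ for every admissible $\lambda$ with $j>J$.*

PROOF. For a polynomial $f$ in one or several variables, let $\|f\|$ be the sum of the absolute values of its coefficients, where a monomial of degree $d$ is given weight $R^{2d}$. This norm is submultiplicative. Since $|a_b-a_c|\ge(b-c)^2$ and $z_i\ge R+i-1$,
$$\|L_b\|\le\frac{(2R^2)^{r-1}}{[(b-1)!\,(r-b)!]^2}\le e^{O(n)},$$
$$\frac{\|Q_1\|}{|Q_1(a_b)|}\le\prod_{i>q}\frac{z_i+R}{z_i-R+1}\le\prod_{i=1}^m\Big(1+\frac ni\Big)\le2^{n+m}.$$
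As $m\le sn/2$, it follows that $\|f_b\|\le e^{O(sn)}$. The implied constants in this proof are independent of $J$ and $T$.

Let $M_{cb}(u)$ be the value at $a_c$ of the polynomial of degree less than $r$ that interpolates $f_b$ at $u_1,\dots,u_r$. Then $f_b(u_i)=\sum_cL_c(u_i)M_{cb}(u)$, and hence
$$P_H=\det[M_{cb}]_{c,b\in H}.$$
By Newton's formula, the interpolant of the monomial $w^d$ takes at $a_c$ the value
$$\sum_{t=0}^{\min(d,r-1)}\mathsf h_{d-t}(u_1,\dots,u_{t+1})\prod_{i\le t}(a_c-u_i),$$
where $\mathsf h_{d-t}$ is the complete homogeneous symmetric polynomial. This expression has total degree at most $d$ and norm at most $\sum_t\binom dt2^tR^{2d}\le3^dR^{2d}$. So $M_{cb}$ has total degree at most $r+m-q\le6(m-q)$ and norm at most $e^{O(sn)}$.

Put $K'=6K$. It follows that $\|P_1\|\le e^{O(sn)}$ and that $P_1$ has total degree at most $K'(m-q)$. By (11), its degree in each single variable is at most $m-q$. Since $\ell_i/R\le2y_i$ and $y_1\ge\dots\ge y_r\ge1$, we obtain
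$$|P_1(u(\lambda))|\le e^{O(sn)}\prod_{i\le K'}y_i^{2(m-q)}.\tag{16}$$

Suppose that $j>K'$, and let $F=\prod_{i>K'}F_i$. The numbers $B(x_i)$ and $y_i$ are at least $1$ and are nonincreasing in $i$. For large $n$ we have $r-K'\le3(\lfloor r/2\rfloor-K')$. Thus each of the next two products is at most the cube of its part with $i\le r/2$, and Lemma 2(c) and (14) yield
$$\prod_{K'<i\le j}B(x_i)\le F^{3s/8},\qquad\prod_{K'<i\le r}y_i\le F^{15/n}.$$
By (12), (16) and Lemma 2(a), there is an absolute constant $C_1$ such that
$$|P(u(\lambda))|\le e^{C_1sn}F^{3s/8}\prod_{i\le K'}y_i^{2m}.$$
On the other hand, (14) gives, for large $n$,
$$D_\lambda\ge F\prod_{i\le K'}y_i^{2r-3i+1}\prod_{i>K'}y_i^{-K'}\ge F^{7/8}\prod_{i\le K'}y_i^{n-3K'}.$$
Because $T\ge9K$, we have $2m\le s(n-3K')$. Therefore
$$|P(u(\lambda))|\,D_\lambda^{-s}\le e^{C_1sn}F^{-s/2}.$$

Choose an integer $J$ with $(J-K')\delta/60\ge C_1+3$, and let $n$ be large enough that $J\le r/2$. If $j>J$, then $F\ge k^{(J-K')\delta n/30}$ by (14) and (15). The last display is then at most $k^{-3sn}$, which is at most $\varepsilon$ by (10). $\square$

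LEMMA 4. *The constant $T$ can be chosen so that, for an absolute constant $C_2$,*
$$|P(u(\lambda))|\le n^{3C_2s}\,\varepsilon D_\lambda^s$$
*for every admissible $\lambda$ with $j\le J$.*

PROOF. Put $E=\sum_{i\le j}[V(p_i)-V(h_i)]$. Since $V$ is increasing, $V(p_i)-V(h)\ge v(x_i)$ for each hole $h$. In particular,
$$E\ge\sum_{i\le j}v(x_i)\ge n\sum_{i\le j}\log(1+x_i/n).\tag{17}$$

In the matrix $[L_b(\ell_i^2)]$, the rows with $i>j$ are distinct unit vectors. Expanding along them gives
$$D_\lambda=\frac{\prod_{i\le j}\chi(p_i^2)}{\prod_{i\le j}|\chi'(h_i^2)|}\,|\det Z|,\qquad Z=\Big[\frac1{p_i^2-h_b^2}\Big]_{i,b\le j}.$$
All nonzero differences among the squares $p_i^2$ and $h_b^2$ have modulus between $1$ and $p_1^2$. So the entries of $Z$ are at most $1$, and Cauchy's determinant formula gives $|\det Z|\ge p_1^{-2j^2}$. For either parity of $n$, each $p=p_i$ and each hole $h$ satisfy
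$$\chi(p^2)\ge\frac{(p+R-1)!}{(p-R)!},\qquad|\chi'(h^2)|\le(R+h-1)!\,(R-h-1)!.$$
By Stirling's formula,
$$D_\lambda\ge p_1^{-C_2}e^E,\tag{18}$$
where $C_2$ depends only on $J$.

We expand the numerator of $P_H$ in the same way. If $H$ contains an index $b$ for which $\rho_b$ is not a hole, then the numerator has a zero row. Otherwise we may identify $H$ with a set of holes. After cancelling row and column factors,
$$P_H(u(\lambda))=\frac{\det[\gamma_{ib}Z_{ib}]}{\det Z},\qquad\gamma_{ib}=\begin{cases}Q_1(p_i^2)/Q_1(h_b^2)-1,&h_b\in H,\\1,&h_b\notin H.\end{cases}\tag{19}$$
If $j\le K$, then every set of holes occurs in the sum defining $P_1$. Multilinearity gives $P_1(u(\lambda))=\prod_iQ_1(p_i^2)/Q_1(h_i^2)$, and so
$$|P(u(\lambda))|=\prod_{i\le j}Q[p_i,h_i].\tag{20}$$
If $K<j\le J$, we multiply out the determinants in (19) and use (12). This gives
$$|P(u(\lambda))|\le4^jj!\,p_1^{2j^2}\max_{\omega,I}\ \prod_{i\in I}Q[p_i,h_{\omega(i)}]\prod_{i\notin I}Q_0[p_i,h_{\omega(i)}],\tag{21}$$
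where $\omega$ ranges over the permutations and $I$ over the subsets of $\{1,\dots,j\}$.

By (6) and Lemma 2, for large $n$,
$$Q[p_i,h]\le p_1^5\,\varepsilon\,e^{\sigma(V(p_i)-V(h))},\qquad Q_0[p_i,h]\le e^{s(V(p_i)-V(h))/8}.$$
Recall that $\sigma\ge s/2$ and $\varepsilon\le1$. Thus the product in (20), and every product in (21) with $I\neq\varnothing$, is at most $p_1^{5j}\varepsilon e^{\sigma E}$. The case $I=\varnothing$ arises only for $j>K$. Then $E\ge8n\log k$ by (15), (17) and the choice of $K$, so by (10) the product is at most
$$e^{sE/8}\le e^{-3sE/8}e^{\sigma E}\le\varepsilon e^{\sigma E}.$$
After increasing $C_2$, still in terms of $J$ alone, we have $|P(u(\lambda))|\le p_1^{C_2}\varepsilon e^{\sigma E}$ in all cases.

Finally, $p_1\le n(1+x_1/n)$ and $(s-\sigma)n\ge2sT$. By (17) and (18),
$$|P(u(\lambda))|\,D_\lambda^{-s}\le\varepsilon\,p_1^{3C_2s}e^{-(s-\sigma)E}\le\varepsilon\,n^{3C_2s}(1+x_1/n)^{3C_2s-2Ts}.$$
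It remains to take $T=\max(9K,2C_2)$. $\square$

PROOF OF THEOREM 2. By Lemmas 3 and 4, the polynomial $P$ in (11) satisfies $|P(u(\lambda))|\le n^{3C_2s}\varepsilon D_\lambda^s$ for all $\lambda\ne0$. To estimate $\varepsilon$, put $\theta(t)=\pi/(2t+2)$. On $[\sigma,s]$, the function $-(t+1)\log\sin\theta(t)$ has derivative
$$-\log\sin\theta(t)+\theta(t)\cot\theta(t)\le\log k+1\le2\log k.$$
Moreover, $n(s-\sigma)\le2s(T+2)$, $\theta(s)=\pi/k$ and $s+1=k/2$. Hence
$$\varepsilon\le k^{4(T+2)s}[\sin(\pi/k)]^{kn/2}.$$
This proves Theorem 2, and with it Theorem 1. $\square$

**5. Application to diameters and product-free sets.** Let $C$ be the constant in Theorem 1. Since $\sin(\pi/k)\le\pi/k$, that theorem gives
$$\Delta_n(\nu)\le1+(\pi^nn^C/\nu)^{1/(n-C)}\qquad\text{for }n\ge2C.\tag{22}$$
In the other direction, (4) gives
$$\Delta_n(\nu)\ge\frac{\pi}{\arcsin[(\pi n\nu)^{1/(n-1)}]}\qquad\text{for }\pi n\nu\le1.\tag{23}$$

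THEOREM 3. (a) *For every $L>0$ there is a constant $C_L$ such that $\Delta_n(\nu)\le C_L\nu^{-1/n}$ for all $n\ge3$ and $e^{-Ln^2}\le\nu\le1$. The same bound holds on $\mathrm{Spin}(n)$. On both groups, no bound $O(\nu^{-1/n})$ holds along a sequence with $n^{-2}\log(1/\nu)\to\infty$.*

(b) *If $n\to\infty$ with $n^{-1}\log(1/\nu)\to\infty$ and $n^{-2}\log(1/\nu)\to0$, then*
$$\Delta_n(\nu)=(\pi+o(1))\,\nu^{-1/n}.$$

(c) *If $0<\beta<1$ and $\pi/\arcsin\beta$ is not an integer, then for all large $n$,*
$$\Delta_n(\beta^n)=\lceil\pi/\arcsin\beta\rceil.$$

PROOF. If $n\ge2C$ and $\nu\ge e^{-Ln^2}$, then $\nu^{-1/(n-C)}\le e^{2CL}\nu^{-1/n}$, so (22) gives the upper bound in (a). For $n<2C$, the number $\nu$ is bounded below in terms of $L$. In that case we use Kemperman's inequality $\mu(AA')\ge\min\{1,\mu(A)+\mu(A')\}$ for nonempty compact sets, together with the fact that a set of measure greater than $1/2$ has square $G$.

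A subset of $\mathrm{Spin}(n)$ of measure at least $\nu$ contains a compact set $A$ of measure at least $\nu/2$. Let $k=\Delta_n(\nu/2)$, and let $z$ be the nontrivial element in the kernel of the covering map to $SO(n)$. The closed sets $A^k$ and $zA^k$ cover the connected group $\mathrm{Spin}(n)$, so they meet. Hence $A^k$ contains both $g$ and $zg$ for some $g$, and
$$A^{2k}\supset A^kg\cup zA^kg=\mathrm{Spin}(n).$$
This proves the upper bound for $\mathrm{Spin}(n)$.

By (23), $\nu^{1/n}\Delta_n(\nu)\ge c\,\nu^{-1/(n(n-1))}$ for an absolute constant $c>0$ when $\pi n\nu\le1$. Preimages of caps give the same lower bound on $\mathrm{Spin}(n)$. This completes the proof of (a).

Part (b) follows directly from (22) and (23). For (c), let $k=\lceil\pi/\arcsin\beta\rceil\ge3$, so that
$$\sin(\pi/k)<\beta<\sin(\pi/(k-1)).$$
For large $n$, Theorem 1 gives $\Delta_n(\beta^n)\le k$, and (4) applied to $S_{\pi/(k-1)}$ gives $\Delta_n(\beta^n)>k-1$. $\square$

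COROLLARY 1. *Let $\alpha_n$ be the supremum of the measures of the measurable product-free subsets of $SO(n)$. Then, for $n\ge3$,*
$$\frac1{\pi n}\Big(\frac34\Big)^{n/2}\le\alpha_n\le(3n)^C\Big(\frac34\Big)^{n/2}.$$
*In particular, $\alpha_n^{1/n}\to\sqrt3/2$.*

PROOF. If $A$ is product-free, then $AAA^{-1}$ does not contain the identity, and Theorem 1 applies with $k=3$.

For the lower bound we use the real form of the example in Gowers (2008), namely $A=\{g:\langle ge_1,e_1\rangle<-1/2\}$. If $g,g'\in A$, then $gg'e_1$ makes an angle less than $\pi/3$ with $-ge_1$, which in turn makes an angle less than $\pi/3$ with $e_1$. Thus $\langle gg'e_1,e_1\rangle>-1/2$, and $A$ is product-free. Its measure equals $\mu(S_{\pi/3})$, and (4) applies. $\square$

EXAMPLE. For large $n$, every measurable $A\subset SO(n)$ satisfies $A^3=SO(n)$ if $\mu(A)\ge0.87^n$, $A^4=SO(n)$ if $\mu(A)\ge0.71^n$, and $A^5=SO(n)$ if $\mu(A)\ge0.59^n$. The three statements become false when the bases are lowered to $0.86$, $0.70$ and $0.58$, respectively.
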